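\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\EE}{\mathbf E}
\newcommand{\D}{\partial}
\newcommand{\bk}{\mathbf k}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\osc}{\operatorname{osc}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title{Modulation of periodic traveling waves for all time and past wave breaking}
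\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that modulations of diffusively stable planar periodic waves of multi-D reaction diffusion systems follow a viscous eikonal equation for as long as the predicted wave vector stays in the stable range and has small local oscillation. The modulation may be large and nonlocalized, the diffusion anisotropic, and the time interval infinite. This gives validity of large-amplitude modulations past the formation of shocks, global validity of large rarefaction waves and of the Cross--Newell equation, and nonlinear stability of periodic waves under arbitrary small bounded perturbations of the wave vector. The key step is that local exponential averages of a suitable phase are approximate sub- and supersolutions of a scalar equation, although the system has no maximum principle. For smooth modulations we also obtain validity to all orders in $L^\infty$.
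\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Formally, the phase of a slowly modulated periodic wave obeys a Hamilton--Jacobi equation with a small viscous correction \cite{HK,CN,DSSS}. M\'etivier and Zumbrun \cite{MZ} justified the inviscid equation for large-amplitude modulations in any dimension. Their theorem concerns bounded intervals of slow time on which the phase is smooth, with square-integrable second derivatives, and it assumes Laplacian diffusion. The formal theory continues to make predictions after the phase develops shocks, and on all longer time scales. In this paper we prove those predictions as long as the shocks are weak. We also remove the hypotheses of localization and isotropy from the smooth theory.

\medskip
{\bf Notation:} We write $z=(t,x)$, $\nabla=\nabla_x$, $\D=(\D_t,\nabla)$, $\langle z\rangle=(1+|z|^2)^{1/2}$, and $\BB(x,r)$ for a closed ball in $\R^d$. Repeated Latin indices are summed from $1$ to $d$ and Greek ones from $0$ to $d$, with $\D_0=\D_t$. A prime on a profile means $\D_\theta$, and $\TT=\R/2\pi\Z$.

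\subsection{Periodic waves and the viscous eikonal equation}

Consider the system
\begin{equation}\label{rd}
\D_tu+f(u)=D_{ij}\D_i\D_ju,\qquad x\in\R^d,\quad u\in\R^n,
\end{equation}
where $f$ is smooth and the constant real matrices $D_{ij}=D_{ji}$ are strictly parabolic: the eigenvalues of $D(\xi)=D_{ij}\xi_i\xi_j$ have positive real part for $\xi\neq0$. In the slow variables $(\eps t,\eps x)$ it becomes
\begin{equation}\label{rdeps}
\eps\D_tu+f(u)=\eps^2D_{ij}\D_i\D_ju.
\end{equation}

\begin{ass}\label{ass1}
For $k$ in an open set $\cK\subset\R^d\setminus\{0\}$ there are smooth functions $\omega(k)$ and $p(k,\theta)$, the latter of least period $2\pi$ in $\theta$, with
\begin{equation}\label{prof}
\omega(k)p'+f(p)=D(k)p''.
\end{equation}
\end{ass}

Writing $\bk=(\omega(k),k)$, we thus have exact solutions $p(k,\theta+\bk\cdot z)$ of \eqref{rd}.

\begin{ass}\label{ass2}
For each $k\in\cK$, the operators on $L^2(\TT)$
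$$
L_\xi=D_{jl}(k_j\D_\theta+i\xi_j)(k_l\D_\theta+i\xi_l)-\omega\D_\theta-f'(p),\qquad\xi\in\R^d,
$$
satisfy the following. (i) Zero is an algebraically simple eigenvalue of $L_0$, whose other eigenvalues have negative real part. (ii) For $\xi\notin\Z k$, all eigenvalues of $L_\xi$ have negative real part. (iii) The eigenvalue issuing from zero satisfies $\Re\lambda_*(\xi)=-\xi\cdot B(k)\xi+O(|\xi|^3)$, with $B(k)$ symmetric positive definite.
\end{ass}

This is Schneider's diffusive stability condition \cite{S}, the one used in \cite{MZ}. The associated \emph{viscous eikonal equation} is
\begin{equation}\label{eik}
\cH[\Phi]:=\D_t\Phi-\omega(\nabla\Phi)-B(\nabla\Phi):\nabla^2\Phi=0.
\end{equation}

Fix a compact set $K\subset\cK$, on which all constants may depend. Set $V=0$ if $\omega$ is constant, as for stationary Turing patterns, and $V=1$ otherwise. Redefine $\omega$ and $B$ outside a neighborhood of $K$ so that they are bounded on $\R^d$ with all derivatives, $B\ge\beta_0I>0$, and $\omega$ is still constant if $V=0$. Then \eqref{eik} has a unique global Lipschitz-in-$x$ solution for all Lipschitz data $\Phi_0$ (Appendix \ref{s:app}).

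\subsection{Validity for unbounded times}

Let $\sigma=19/20$ if $V=1$ and $\sigma=19/40$ if $V=0$. Given $\delta\in(0,1)$, the \emph{window} at $(t,x)$ is the set of $(s,y)$ with $s>0$ and
$$
0\le t-s\le|\log\delta|+t^{19/20},\qquad|y-x|\le|\log\delta|+t^\sigma.
$$
Let $\osc(t)$ be the supremum of $|\nabla\Phi(s,y)-\nabla\Phi(t,x)|$ over all $x$ and all such $(s,y)$.

\begin{defn}
A solution $\Phi$ of \eqref{eik} is \emph{$\delta$-admissible} on $[0,T)$ if $\nabla\Phi\in K$ there (a.e.\ at $t=0$) and $\osc(t)\le\delta$ for $0<t<T$.
\end{defn}

For large $t$ the windows are narrow compared with the natural length scale of \eqref{eik}, which is $t$ if $V=1$ and $\sqrt t$ if $V=0$. An admissible wave vector may therefore range over all of $K$. It may also contain shock layers of strength up to $\delta$. Our main result is the following.

\begin{theo}\label{main}
Under Assumptions \ref{ass1}--\ref{ass2}, there are $\delta_0,C>0$ with the following property. Let $0<\delta\le\delta_0$ and $0<T\le\infty$, let $\Phi$ be $\delta$-admissible on $[0,T)$, and let
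\begin{equation}\label{data}
\|u_0-p(\nabla\Phi_0,\Phi_0)\|_{L^\infty}\le\delta.
\end{equation}
Then the solution of \eqref{rd} with data $u_0$ exists on $[0,T)$, and there is a phase $\Psi$, smooth for $t>0$, such that at each time $0<t<T$
\begin{gather}
\|u-p(\nabla\Psi,\Psi)\|_{L^\infty}+\|\nabla\Psi-\nabla\Phi\|_{L^\infty}\le C\delta,\label{est1}\\
\|\Psi-\Phi\|_{L^\infty}\le C\delta\,t^{2/5}.\label{est2}
\end{gather}
If $T=\infty$ and $\osc(t)\to0$ as $t\to\infty$, then the left side of \eqref{est1} tends to zero.
\end{theo}

The constants do not depend on $T$. Admissibility concerns only the scalar equation \eqref{eik}, and we verify it in three situations. In each, Assumptions \ref{ass1}--\ref{ass2} are in force.

\begin{cor}[Past wave breaking]\label{corshock}
Let $\psi$ be the viscosity solution of $\D_t\psi=\omega(\nabla\psi)$ with data $\psi_0$, and let $T_*\ge0$. Suppose that $\nabla\psi$ is uniformly continuous on $[0,T_*]\times\R^d$, with values in a compact subset of the interior of $K$, and has bounded derivatives of all orders on $[0,T']\times\R^d$ whenever $0<T'<T_*$. Then for each small $\delta>0$ there is $T>T_*$ such that, for all small $\eps$, every solution $u^\eps$ of \eqref{rdeps} with
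$\|u^\eps(0)-p(\nabla\psi_0,\psi_0/\eps)\|_{L^\infty}\le\delta$
exists on $[0,T]$ and satisfies there, for some phase $\Psi^\eps$,
$$
\|u^\eps-p(\nabla\Psi^\eps,\Psi^\eps/\eps)\|_{L^\infty}\le C\delta,\qquad\|\Psi^\eps-\psi\|_{L^\infty}=O(\sqrt\eps).
$$
\end{cor}

Here $T_*$ may be the time at which $\nabla^2\psi$ blows up. Both $\delta$ and $T$ are independent of $\eps$.

\begin{cor}[Large amplitude, all time]\label{corlarge}
For each small $\delta>0$ there is $\rho>0$ such that $\Phi$ is $\delta$-admissible on $[0,\infty)$, with $\osc(t)\to0$, in each of the following cases.

(a) $\omega$ is constant, $K$ is convex, and $\nabla\Phi_0$ takes values in $K$ and has oscillation at most $\delta/4$ on balls of radius $\rho$.

(b) $d=1$, $K$ is an interval on which $\omega''\ne0$, and $k_0=\D_x\Phi_0\in C_b^\infty(\R;K)$ satisfies $\omega''(k_0)\D_xk_0\le0$ and $|\D_xk_0|\le1/\rho$.

Hence all conclusions of Theorem \ref{main} hold with $T=\infty$ for data satisfying \eqref{data}.
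\end{cor}

Case (b) covers rarefaction waves of large amplitude. In case (a) with $\omega=0$, equation \eqref{eik} is the Cross--Newell phase diffusion equation \cite{CN}. It is invariant under the scaling $\Phi=\eps^{-1}\psi(\eps^2t,\eps x)$, and \eqref{est2} bounds the error in $\psi$ by $C\delta\eps^{1/5}T^{2/5}$ at diffusive time $T=\eps^2t$.

\begin{cor}[Stability under wave vector perturbations]\label{corstab}
Let $k_*\in\cK$. If $\Phi_0$ is Lipschitz and
$$
\delta:=\|\nabla\Phi_0-k_*\|_{L^\infty}+\|u_0-p(k_*,\Phi_0)\|_{L^\infty}
$$
is small enough, then the solution of \eqref{rd} is global, and there is a phase $\Psi$ satisfying \eqref{est2} and
$$
\|u-p(k_*,\Psi)\|_{L^\infty}+\|\nabla\Psi-k_*\|_{L^\infty}\le C\delta\qquad\text{for all }t>0.
$$
\end{cor}

\subsection{Higher-order expansion}

While the phase is smooth, more precise information is available. As in \cite{MZ}, one constructs approximate solutions of \eqref{rdeps},
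\begin{equation}\label{wkb}
u^{\eps,m}=\sum_{j=0}^m\eps^jU_j\Big(t,x,\frac\psi\eps+\sum_{l<m}\eps^l\varphi_l\Big),\qquad U_0=p(\nabla\psi,\theta).
\end{equation}

\begin{theo}\label{smooth}
Under Assumptions \ref{ass1}--\ref{ass2}, let $\D_t\psi=\omega(\nabla\psi)$ on $[0,T]\times\R^d$, where $\nabla\psi$ takes values in $K$ and has bounded derivatives of all orders. For each $m\ge2$ there are an approximate solution \eqref{wkb}, with residual $O(\eps^{m+1})$ in $L^\infty$, and constants $c_0,C>0$ such that the following holds for small $\eps$. If $\nu:=\|u_0-u^{\eps,m}(0)\|_{L^\infty}\le c_0\eps$, then the solution of \eqref{rdeps} with data $u_0$ exists on $[0,T]$ and
$$
\|u-u^{\eps,m}\|_{L^\infty([0,T]\times\R^d)}\le C(\eps^m+\nu).
$$
\end{theo}

\subsection{Discussion and open problems}

The closest large-amplitude result is that of \cite{MZ}. Nonlocalized modulations, general parabolic diffusion, and the diffusive scaling with its viscous shocks are all posed there as open problems. Theorem \ref{smooth} settles the first two, in $L^\infty$ rather than Sobolev norms and without counting derivatives. Theorem \ref{main} addresses the third, for arbitrarily long times. It also allows initial errors of size independent of $\eps$, in place of $O(\eps^{m+1})$. The earlier work \cite{DSSS} treats small modulations in one dimension on bounded rescaled time intervals, and constructs weak shock profiles and studies their stability.

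The global-in-time results for general systems that we know of concern phases $k_*\cdot x+\gamma$ with $\gamma$ sublinear. In one dimension, small phase offsets are treated in \cite{SSSU,JNRZ}, large ones in \cite{IS}, and bounded perturbations in \cite{R}. The most general result is that of Alexopoulos and de Rijk \cite{AR}, who allow any bounded $\gamma$ with sufficiently small derivative. They record stability under wavenumber offsets as an open question \cite[Remark 1.1]{AR}. Corollary \ref{corstab} answers it, in every dimension and with no condition on $\nabla^2\omega$. For doubly periodic patterns, Melinand and Rodrigues \cite{MR} allow unbounded sublinear $\gamma$ with $\Delta\gamma\in L^1$. Mixing of different wavenumbers was known for the one-dimensional real Ginzburg--Landau equation \cite{BK,GM}. For the data they cover, these works give decay rates and phase asymptotics finer than ours. In particular, the error \eqref{est2} is negligible on the hyperbolic and diffusive scales, but it does not locate individual crests at large times.

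Several ideas in the proof are borrowed. Improvement of flatness by compactness, and the passage from an approximation rate to a Lipschitz bound by iteration over scales, come from homogenization \cite{AL,AS}. Liouville theorems for periodic operators are derived from Floquet theory in \cite{KP}. The proof of Lemma \ref{doubling} is the modulus of continuity argument of \cite{AC}. The averages of Section \ref{s:comp} are a Cole--Hopf version of sup- and inf-convolution \cite{LL}, and the Cole--Hopf transform is also used in \cite{R}. What we believe to be new is that the variance produced by these averages absorbs the remainder in the phase equation, even inside shock layers.

Two problems remain open here. One is the treatment of strong shocks, which should require a stability hypothesis on the shock layer itself. The other is the case of conservation laws, also raised in \cite{MZ}, where the modulation equations form a system and have no comparison principle.

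\section{The phase equation}\label{s:phase}

The solutions we construct stay close to the profiles, so we may assume that $f$ and all its derivatives are bounded. Solutions of \eqref{rd} with bounded data are then global. All wave vectors below lie within a small fixed distance of $K$. Fix $\Lambda\ge1$ larger than four times every wavelength $2\pi/|k|$, and set
$$
Q_r(z)=[t-r,t]\times\BB(x,\Lambda r).
$$

We use the following standard consequences of the Gaussian bounds for the fundamental solution of $\D_t-D_{ij}\D_i\D_j$ \cite[Ch.\ 9]{F}. A bounded solution of \eqref{rd} on $Q_{r+1}$ has bounded derivatives on $Q_r$. A solution of $\D_tZ-D_{ij}\D_i\D_jZ=\mathsf aZ$, where $\mathsf a$ has bounded derivatives, satisfies $\|Z\|_{C^l(Q_r)}\le C\|Z\|_{L^2(Q_{r+1})}$. Finally, two solutions of \eqref{rd} satisfy
\begin{equation}\label{gronwall}
|u-\tilde u|(t,x)\le Ce^{Ct}\,\|e^{-|\cdot-x|}(u-\tilde u)(0)\|_{L^\infty}.
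\end{equation}

\subsection{Correctors}

Let $(\cdot,\cdot)$ be the scalar product of $L^2(\TT,d\theta/2\pi)$. Put $L=L_0$ and $A_j=2D_{lj}k_l\D_\theta$, so that $L_\xi=L+i\xi_jA_j-D(\xi)$. Define $h(k,\theta)$ by $L^*h=0$ and $(h,p')=1$. Differentiating \eqref{prof} gives
\begin{equation}\label{pk}
L\D_{k_j}p+A_jp'=c_jp',\qquad c_j:=\D_{k_j}\omega=(h,A_jp').
\end{equation}
By the Fredholm alternative there are unique smooth $h_j(k,\theta)$ with
\begin{equation}\label{hj}
L^*h_j+A_j^*h=c_jh,\qquad(h_j,p')=0.
\end{equation}
The eigenfunction for $\lambda_*$ is $p'+i\xi_jw_j+O(|\xi|^2)$, where $Lw_j+A_jp'=c_jp'$ and $(h,w_j)=0$. The quadratic part of $\lambda_*$ is then $-\xi_i\xi_j[(h,D_{ij}p')+(h,A_iw_j)]$. By \eqref{hj}, $(h,A_iw_j)=-(h_i,Lw_j)=(h_i,A_jp')$. Therefore
\begin{equation}\label{B}
B\text{ is the symmetric part of the matrix }(h,D_{ij}p')+(h_i,A_jp').
\end{equation}

\subsection{A local phase}

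Let $\Gamma_k=\{\gamma\in\R^d:k\cdot\gamma\in2\pi\Z\}$, and consider the map
$$
J(\theta,k)=\big(y\mapsto p(k,\theta+k\cdot y)\big)\in L^2(\BB(0,\Lambda)).
$$
It is an immersion. Indeed, if $(b_0+b\cdot y)p'+b\cdot\D_kp=0$, taking differences along $\Gamma_k$ gives $b=0$, and then $b_0=0$. It is injective on each circle $\TT\times\{k\}$, so it embeds a neighborhood of that circle, of size uniform in $k$. Let $\vartheta_k$ be the $\theta$-component of the nearest-point projection onto the image of this neighborhood. It is defined within a fixed distance of $J(\TT,k)$ and has uniformly bounded derivatives of each order. For $k'$ near $k$, it agrees with $\vartheta_{k'}$ near the circle, and $\vartheta_k(J(\theta,k'))=\theta$.

\begin{defn}
A solution $u$ of \eqref{rd} on a cylinder $Q$ is \emph{$(k,a)$-flat}, with phase $\Theta\in C^\infty(Q;\R)$, if $\Theta(t,x)=\vartheta_k(u(t,x+\cdot))$ modulo $2\pi$ whenever $\{t\}\times\BB(x,\Lambda)\subset Q$, and
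$$
g_k:=|\D\Theta-\bk|+|u-p(k,\Theta)|\le a\quad\text{on }Q.
$$
\end{defn}

Throughout, $a$ is below a small fixed constant. Since $|g_k-g_{k'}|\le C|k-k'|$, a $(k,a)$-flat solution is $(k',a+C|k-k'|)$-flat, with the same phase, for $k'$ near $k$. Put $N_k(z)=\|g_k\|_{L^2(Q_{10}(z))}$.

\begin{lem}\label{basic}
If $u$ is $(k,a)$-flat on $Q_{10}(z)$, then for every $l$
$$
\|\D\Theta-\bk\|_{C^l(Q_5(z))}+\|u-p(k,\Theta)\|_{C^l(Q_5(z))}\le C_lN_k(z).
$$
\end{lem}

\begin{proof}
By Poincar\'e's inequality there is an affine $\ell$ with $\D\ell=\bk$ such that $\Theta-\ell$, and hence $u-p(k,\ell)$, is $O(N_k(z))$ in $L^2(Q_{10})$. The second function is a difference of solutions, so by the interior estimates it is $O(N_k(z))$ in $C^{l+1}(Q_6)$. Applying $\vartheta_k$ to both solutions gives the same bound for $\Theta-\ell$ in $C^{l+1}(Q_5)$. No multiple of $2\pi$ occurs, because $\Theta-\ell$ is small in $L^2$.
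\end{proof}

\subsection{The corrected phase}

Let $e(k)=2\pi k/|k|^2$, and define
\begin{equation}\label{Psi}
\begin{aligned}
\tilde\Theta(t,x)&=\int_{-1}^1(1-|s|)\,\Theta\big(t,x+s\,e(\nabla\Theta(t,x))\big)\,ds,\\
\Psi&=\tilde\Theta+h(\nabla\tilde\Theta,\tilde\Theta)\cdot\big(u-p(\nabla\tilde\Theta,\tilde\Theta)\big).
\end{aligned}
\end{equation}
No reference wave vector enters \eqref{Psi}. The next result therefore applies to one and the same $\Psi$ for every $k$ with respect to which $u$ is flat.

\begin{prop}\label{phaseprop}
Let $u$ be $(k,a)$-flat on $Q$. On the set $\{z:Q_{10}(z)\subset Q\}$ we have
\begin{equation}\label{Psibd}
|\Psi-\Theta|+|\D\Psi-\bk|+|\D^2\Psi|+|u-p(\nabla\Psi,\Psi)|\le CN_k,
\end{equation}
and there are smooth $F_{\alpha\beta}$ and $G$, depending on $k$, with $|F_{\alpha\beta}|\le CN_k$ and $|G|\le CN_k^2$, such that
\begin{equation}\label{phaseeq}
\D_t\Psi-\omega(k)-c(k)\cdot(\nabla\Psi-k)-B(k):\nabla^2\Psi=\D_\alpha\D_\beta F_{\alpha\beta}+G.
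\end{equation}
\end{prop}

\begin{proof}
Write $O_j$ for a function which, together with each of its derivatives, is bounded by a constant times $N_k^j$. All spatial shifts below have total length at most $\Lambda$, so they are covered by Lemma \ref{basic}. Write $X\equiv Y$ if $X-Y$ is a sum of terms $\D_\alpha\D_\beta O_1$ and $O_2$. This relation is preserved by differentiation.

({\it Freezing $k$.}) Let $e=e(k)$ and $\bar X(t,x)=\int_{-1}^1(1-|s|)X(t,x+se)\,ds$. Set
$$
\phi=\bar\Theta,\qquad q=(q_0,\dots,q_d)=\D\phi-\bk,\qquad v=u-p(k,\phi).
$$
The weight $1-|s|$ is even and has mass one, so $\phi-\Theta$, $q$ and $v$ are $O_1$. For the same reason the linear part $k\cdot x$ of $\Theta$ does not contribute to $\tilde\Theta-\phi$. As $\nabla\Theta-k$ and $e(\nabla\Theta)-e$ are $O_1$, we get $\tilde\Theta-\phi=O_2$. Evaluating all profiles at $(k,\phi)$ from now on, we obtain
\begin{equation}\label{Psiexp}
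\Psi=\phi+h\cdot v-(h\cdot\D_{k_j}p)\,q_j+O_2,
\end{equation}
which proves \eqref{Psibd}.

({\it Oscillating coefficients.}) We claim that $b(\phi)\bar X\equiv0$ if $X=O_1$ and $b$ is smooth, $2\pi$-periodic and of mean zero. Let $Y_s=b(\phi-2\pi s)X$. Since $\phi(t,x+se)=\phi(t,x)+2\pi s+O_1$,
$$
b(\phi)\bar X=\int_{-1}^1(1-|s|)Y_s(t,x+se)\,ds+O_2\equiv\int_{-1}^1(1-|s|)\big(Y_s+s\,e\cdot\nabla Y_s\big)\,ds,
$$
by Taylor's formula with integral remainder. The Fourier transform of $(1-|s|)_+$ has double zeros on $2\pi\Z\setminus\{0\}$. Hence $\int(1-|s|)s^lb(\theta-2\pi s)\,ds=0$ for $l=0,1$ and all $\theta$, and the claim follows. The functions $q_\alpha$ and $\D_iq_j$ have the form $\bar X$. So, modulo $\equiv$, their periodic coefficients may be replaced by mean values.

({\it The equation.}) Substituting $u=p(k,\phi)+v$ in \eqref{rd} gives
$$
\D_tv+f'(p)v-D_{ij}\D_i\D_jv+q_0p'-q_jA_jp'-\D_iq_j\,D_{ij}p'=O_2.
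$$
Multiply by $\zeta(\phi)$, with $\zeta$ smooth and periodic. By the Leibniz rule and the claim,
\begin{equation}\label{tested}
\D_t(\zeta\cdot v)-L^*\zeta\cdot v-\D_j(A_j^*\zeta\cdot v)+(\zeta,p')q_0-(\zeta,A_jp')q_j-(\zeta,D_{ij}p')\D_iq_j\equiv0.
\end{equation}
Taking $\zeta=h_i$, applying $\D_i$, and using $(h_i,p')=0$, we find
$$
-\D_i(L^*h_i\cdot v)-(h_i,A_jp')\D_iq_j\equiv0.
$$
Add this to \eqref{tested} with $\zeta=h$. By \eqref{pk}--\eqref{B}, the sum is
\begin{equation}\label{summed}
(\D_t-c\cdot\nabla)(h\cdot v)+q_0-c_jq_j-B_{ij}\D_iq_j\equiv0.
\end{equation}
With $\mathcal T=\D_t-c\cdot\nabla-B:\nabla^2$, this says $\mathcal T(\phi-\bk\cdot z+h\cdot v)\equiv0$. Differentiating \eqref{summed} also gives $\mathcal Tq_l\equiv\D_l(q_0-c_jq_j)\equiv0$. By \eqref{Psiexp} and the claim, $\Psi\equiv\phi+h\cdot v-(h,\D_{k_l}p)q_l$. Thus $\mathcal T(\Psi-\bk\cdot z)\equiv0$, which is \eqref{phaseeq}.
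\end{proof}

\section{Linear estimates}\label{s:lin}

We now use spectral stability to show that $g_k$ is controlled by $\nabla\Psi-k$.

\begin{lem}[Liouville property]\label{liouville}
Let $Z$ be a smooth solution of polynomial growth on $\{t\le0\}$ of
\begin{equation}\label{lin}
\D_tZ+f'(p(k,\theta))Z=D_{ij}\D_i\D_jZ,\qquad\theta=\theta_0+\bk\cdot z.
\end{equation}
Suppose that $\Delta_\gamma Z:=Z(t,x+\gamma)-Z(t,x)$ lies in $L^2(\langle z\rangle^{-d-2}dz)$ for each $\gamma\in\Gamma_k$. Then there are $b_0\in\R$ and $b\in\R^d$ with
\begin{equation}\label{tangent}
Z=\big(b_0+b\cdot(x+ct)\big)p'+b\cdot\D_kp.
\end{equation}
In particular, every bounded solution is a constant multiple of $p'$.
\end{lem}

\begin{proof}
Fix $t\le0$, a constant vector $Y_0$, and $\chi\in C_c^\infty(\R^d\setminus\Z k)$. For $s\le t$,
$$
Y(s,x)=\int e^{i\xi\cdot x}\chi(\xi)\big(e^{(t-s)L_\xi^*}Y_0\big)(\theta_0+\omega s+k\cdot x)\,d\xi
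$$
solves the adjoint of \eqref{lin}. On the support of $\chi$ the operators $L_\xi^*$ are sectorial and analytic in $\xi$, with spectrum uniformly in the open left half-plane. Hence $e^{(t-s)L_\xi^*}Y_0$ and its $\xi$-derivatives decay exponentially in each $H^l(\TT)$. Integration by parts in $\xi$ shows that $Y(s)\to0$ exponentially in Schwartz space as $s\to-\infty$. Since $\int Z\cdot\bar Y\,dx$ is independent of $s$, it vanishes. So the Fourier transform of $Z(t)$ is supported in $\Z k$.

For almost every $t$, $\Delta_\gamma Z(t)\in L^2(\langle x\rangle^{-d-2}dx)$. A Fourier cutoff around one point $jk$ preserves this space and yields $e^{ijk\cdot x}$ times a polynomial. The only polynomials in the space are constants. Thus $\Delta_\gamma Z(t)$ is $\Gamma_k$-periodic, for every $t$ by continuity. It follows that $\gamma\mapsto\Delta_\gamma Z$ is additive. Being continuous, it is linear, and so
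$$
Z=Z_0(t,\theta)+x_jZ_j(t,\theta),\qquad\D_tZ_j=LZ_j,\qquad\D_tZ_0=LZ_0+A_jZ_j.
$$
By Assumption \ref{ass2}(i), a polynomially bounded solution of $\D_tW=LW$ on $t\le0$ is a constant multiple of $p'$. Hence $Z_j=b_jp'$. By \eqref{pk}, the same fact applies to $Z_0-b_j(c_jtp'+\D_{k_j}p)$.
\end{proof}

\begin{prop}[Improvement of flatness]\label{improve}
Given $r\ge1$ and $\eta\in(0,1)$, there are $R\ge r$ and $a_1>0$ such that, if $u$ is $(k,a_1)$-flat on $Q_R(z)$, then for some $k'$
$$
\sup_{Q_r(z)}g_{k'}\le\eta S_k(z),\qquad\text{where }S_k(z)^2=\int_{Q_R(z)}\langle z'-z\rangle^{-d-2}g_k(z')^2\,dz'.
$$
\end{prop}

\begin{proof}
Otherwise there are counterexamples $(u_l,\Theta_l,k_l)$ at $z=0$ with $R=l$ and $a_1=1/l$. We may assume $k_l\to k$ and $\Theta_l(0)\to\theta_0$. The numbers $S_l=S_{k_l}(0)$ are nonzero. They tend to zero because the weight is integrable on $\R^{1+d}$. By Lemma \ref{basic}, $g_{k_l}\le CS_l\langle z\rangle^{d/2+1}$ on $Q_{l-10}(0)$. Hence
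$$
Z_l=S_l^{-1}\big(u_l-p(k_l,\Theta_l(0)+\bk_l\cdot z)\big)
$$
is bounded there by $C\langle z\rangle^{d/2+2}$. By the interior estimates, a subsequence converges in $C^\infty_{\rm loc}(\{t\le0\})$ to a solution $Z$ of \eqref{lin}.

Given $\gamma\in\Gamma_k$, choose $\gamma_l\in\Gamma_{k_l}$ tending to $\gamma$. Then
$$
S_l|\Delta_{\gamma_l}Z_l|=|\Delta_{\gamma_l}u_l|\le g_{k_l}(t,x)+g_{k_l}(t,x+\gamma_l)+C|\gamma_l|\int_0^1g_{k_l}(t,x+s\gamma_l)\,ds.
$$
By Fatou's lemma $Z$ satisfies the hypothesis of Lemma \ref{liouville}, so it has the form \eqref{tangent}. Put $k_l'=k_l+S_lb$ and $\ell_l=\Theta_l(0)+S_lb_0+\bk_l'\cdot z$. Then $u_l-p(k_l',\ell_l)=o(S_l)$ in $C^1(Q_{r+1})$. Applying $\vartheta_{k_l}$ gives $\Theta_l-\ell_l=o(S_l)$ in $C^1(Q_r)$. Thus $g_{k_l'}=o(S_l)$ on $Q_r$, a contradiction.
\end{proof}

Take $r=10$ and apply \eqref{Psibd} with $k'$. This gives $|\nabla\Psi-k'|+|\D^2\Psi|\le C\eta S_k$ at $z$. Since $g_k\le g_{k'}+C|k-k'|$, we have at $z$, with $C$ independent of $\eta$,
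\begin{equation}\label{slave}
|\D^2\Psi|\le C\eta S_k,\qquad g_k\le C\eta S_k+C|\nabla\Psi-k|.
\end{equation}

\section{Comparison estimates}\label{s:comp}

The right side of \eqref{phaseeq} need not decay in time, since shock layers persist. The following proposition removes this difficulty.

\begin{prop}\label{subsuper}
There are $a_2,H_0,C>0$ with the following property. If $u$ is $(k_*,a)$-flat on $Q$, with $a\le a_2$, and $H\ge H_0$, then on $\{z:Q_{3H}(z)\subset Q\}$ there are smooth functions $\Psi^\pm$ with
\begin{equation}\label{pm}
|\Psi^\pm-\Psi|\le CaH,\qquad|\nabla\Psi^\pm-k_*|\le Ca,\qquad\pm\cH[\Psi^\pm]\le CaH^{-2}.
\end{equation}
\end{prop}

\begin{proof}
We choose a small $\eta$, then a large $\lambda$, and then $a_2$ and $H_0$. In this proof $C$ is independent of $\eta$ and $\lambda$, while $C'$ may depend on them. Let $R$ be given by Proposition \ref{improve} with $r=10$, and take $H_0\ge R$.

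({\it Definition.}) For $y\in\R^{1+d}$ let
$$
\varsigma(y)=\big(1-H^{-2}|y+(H,0)|^2\big)_+,\qquad m=5+\lambda aH,\qquad\chi=\varsigma^m\Big/\int\varsigma^m.
$$
With $w=\Psi-\bk_*\cdot z$, set
$$
\Psi^\pm(z)=\bk_*\cdot z\pm\frac1\lambda\log\int\chi(y)e^{\pm\lambda w(z+y)}\,dy.
$$
Fix $z$ and a sign. Let $\mu(y)$ be the probability density proportional to $\chi(y)e^{\pm\lambda w(z+y)}$, and write $\EE X=\int X(z+y)\mu(y)\,dy$. Differentiation gives, with $k:=\nabla\Psi^\pm(z)$,
$$
\D\Psi^\pm(z)=\EE\,\D\Psi,\qquad\nabla^2\Psi^\pm(z)=\EE\,\nabla^2\Psi\pm\lambda\,\EE\big[(\nabla\Psi-k)\otimes(\nabla\Psi-k)\big].
$$
Since $|\D w|\le Ca$, the first two bounds in \eqref{pm} hold, and $u$ is $(k,Ca)$-flat. Average \eqref{phaseeq} for this $k$. As $\EE(\nabla\Psi-k)=0$, we obtain
\begin{equation}\label{gain}
\pm\cH[\Psi^\pm](z)\le|\EE\,\D_\alpha\D_\beta F_{\alpha\beta}|+C\,\EE N_k^2-\beta_0\lambda\cV,\qquad\cV:=\EE|\nabla\Psi-k|^2.
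\end{equation}

({\it Control by the variance.}) On the support of $\chi$, $e^{\pm\lambda w}$ varies by a factor at most $e^{C\lambda aH}\le e^{Cm}$. Also $\varsigma\ge3/4$ on the concentric ball of half the radius. Hence
\begin{equation}\label{tail}
\mu\{\varsigma\le s\}\le(Cs)^m\qquad\text{for all }s>0.
\end{equation}
Let $y'\in Q_R(0)$. Then $|\varsigma(y+y')-\varsigma(y)|\le CR/H$, and $\lambda w$ changes by at most $C\lambda aR$ under this shift. So, for small $a_2$, we have $\mu(y)\le2\mu(y+y')$ wherever $\varsigma(y)\ge C'm/H$. By \eqref{tail}, the remaining set has mass at most $(C'm/H)^m$. This expression decreases in $m$ while $C'm/H\le1/e$, which holds because $m/H\le5/H_0+\lambda a_2$. The mass is therefore at most $(5C'/H)^5$. Since $g_k\le Ca$,
$$
\EE\,g_k(\cdot+y')^2\le2\,\EE g_k^2+C'a^2H^{-2}.
$$
Integrate in $y'$, using the integrability of $\langle y'\rangle^{-d-2}$, to get
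$$
\EE N_k^2+\EE S_k^2\le C\,\EE g_k^2+C'a^2H^{-2}.
$$
By \eqref{slave}, $\EE g_k^2\le C\eta^2\EE S_k^2+C\cV$. For small $\eta$ the term $\EE S_k^2$ can be absorbed. Using \eqref{slave} again,
\begin{equation}\label{var}
\EE N_k^2\le C\cV_1,\qquad\EE|\D^2\Psi|^2\le C\eta^2\cV_1,\qquad\cV_1:=\cV+C'a^2H^{-2}.
\end{equation}

({\it The linear remainder.}) Let $\Xi=\D_y\log\mu$. Then $\D\Xi=\pm\lambda\D^2\Psi+m\D^2\log\varsigma$, and $|\D^2\log\varsigma|\le CH^{-2}\varsigma^{-2}$. By \eqref{tail} and $m\ge5$, we have $\int\varsigma^{-4}\mu\le C$. Therefore
$$
\Big(\int|\D\Xi|^2\mu\Big)^{1/2}\le C\lambda\eta\cV_1^{1/2}+CH^{-2}+C\lambda aH^{-1}.
$$
Since $m\ge5$, no boundary terms arise in the following integrations by parts. First,
$$
\int|\Xi|^4\mu=\int|\Xi|^2\Xi\cdot\D\mu=-\int\operatorname{div}(|\Xi|^2\Xi)\,\mu\le C\int|\Xi|^2|\D\Xi|\,\mu,
$$
so $\int|\Xi|^4\mu\le C\int|\D\Xi|^2\mu$. Second, $\D^2\mu=(\D\Xi+\Xi\otimes\Xi)\mu$, so
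$$
|\EE\,\D_\alpha\D_\beta F_{\alpha\beta}|\le C(\EE N_k^2)^{1/2}\Big(\int|\D\Xi|^2\mu\Big)^{1/2}\le C(1+\lambda\eta)\cV_1+C'aH^{-2}.
$$
Here we used $N_k\le Ca$ for the term $H^{-2}$, and Young's inequality for the term $\lambda aH^{-1}$.

Inserting this and \eqref{var} in \eqref{gain} gives
$$
\pm\cH[\Psi^\pm](z)\le(C+C\lambda\eta-\beta_0\lambda)\cV+C'aH^{-2}.
$$
Choose $\eta$ with $C\eta\le\beta_0/2$, and then $\lambda\ge2C/\beta_0$.
\end{proof}

With $C_0$ the constant of Lemma \ref{barrier}, define
\begin{equation}\label{cyl}
r(\tau)=C_0(V\tau+\sqrt\tau\log\tau),\qquad\cC_\tau(z)=[t-\tau,t]\times\BB(x,r(\tau)).
\end{equation}
All solutions of \eqref{eik} considered from now on have gradient within distance $1$ of the convex hull of $K$.

\begin{cor}\label{local}
There are $\tau_0,C>0$ such that the following holds for $\tau\ge\tau_0$ and $a\le a_2$. Let $u$ be $(k,a)$-flat on $\cC_{2\tau}(z)$. Let $\tilde\Phi$ solve \eqref{eik} from time $t-\tau$, with $|\nabla\tilde\Phi-k|\le a$ on $\cC_\tau(z)$. Then on $[t-\tau,t]\times\BB(x,r(\tau)/2)$,
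$$
|\Psi-\tilde\Phi|\le\sup_{\BB(x,r(\tau))}|\Psi-\tilde\Phi|(t-\tau,\cdot)+Ca\tau^{1/3}.
$$
\end{cor}

\begin{proof}
Take $H=\tau^{1/3}$. For large $\tau$, the functions $\Psi^\pm$ are defined on $\cC_\tau(z)$. The differences $W=\pm(\Psi^\pm-\tilde\Phi)$ satisfy $|\nabla W|\le Ca$ and
$$
\D_tW\le B(\nabla\Psi^\pm):\nabla^2W+C(V+|\nabla^2\tilde\Phi|)|\nabla W|+Ca\tau^{-2/3}.
$$
In view of \eqref{hess}, Lemma \ref{barrier} applies to $W$ minus its initial supremum. The first bound in \eqref{pm} completes the proof.
\end{proof}

\section{Nonlinear convergence}\label{s:nonlin}

\subsection{Propagation of flatness}

By Corollary \ref{local}, a flat solution makes a phase error of order $\tau^{1/3}$ in time $\tau$. By Lemma \ref{doubling}, equation \eqref{eik} turns a phase error $M$ into a gradient error $M\tau^{-1/2}$. The resulting losses are summable over geometric scales, and this is what preserves flatness.

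\begin{proof}[Proof of Theorem \ref{main}]
We choose large constants $\tau_1$, $t_0$, $A$ in this order, and then $\delta_0$. Constants written $C$ are independent of these choices. For $t\ge1$, and for as long as it is defined, let $\Theta(z)$ be a continuous lift of $\vartheta_{\nabla\Phi(z)}(u(t,x+\cdot))$. Put
$$
\cG(t)=\sup_xg_{\nabla\Phi(t,x)}(t,x).
$$
All times below are less than $T$.

({\it Initial layer.}) Let $0<t\le t_0\le|\log\delta|$ and $k=\nabla\Phi(t,x)$. Let $\ell$ be affine with $\D\ell=\bk$ and $\ell(0,x)=\Phi_0(x)$. Admissibility gives $|\nabla\Phi_0-k|\le\delta$ a.e.\ on $\BB(x,|\log\delta|)$. So at time zero, for a.e.\ $y\in\R^d$,
$$
|\Phi_0-\ell|+|u_0-p(k,\ell)|\le C\delta e^{|y-x|}.
$$
Apply \eqref{gronwall} to $u$, and compare $\Phi$ with $\ell\pm C\delta e^{\langle y-x\rangle+Cs}$. Both differences are then at most $C(t_0)\delta$ on $[0,t]\times\BB(x,2\Lambda)$. With the interior estimates, and the lift $\Theta$ nearest to $\Phi$, we obtain
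\begin{equation}\label{layer}
\begin{aligned}
\|u-p(\nabla\Phi,\Phi)\|_{L^\infty}&\le C(t_0)\delta&&(0<t\le t_0),\\
\cG(t)+\|\Theta-\Phi\|_{L^\infty}&\le C(t_0)\delta&&(1\le t\le t_0).
\end{aligned}
\end{equation}

Let $a=A\delta$ with $A\ge2C(t_0)+1$. We assume $\cG\le a$ on $[1,t_1]$ and show that $\cG\le a/2$ there. This proves $\cG\le a$ on $[1,T)$. Indeed, the derivatives of $u$ and $\nabla\Phi$ are bounded near time $t_1$, so $\Theta$ remains defined and $\cG$ continuous slightly beyond $t_1$. By \eqref{layer} we need only consider $t\ge t_0$.

Put $\tau(t)=t^{9/10}$. There is a fixed $t_*\ge2$ such that, for $t\ge t_*$, we have $\tau(t)\ge\tau_0$, and $\cC_{2\tau(t)}(z)$ lies in the window at $z$ and in $\{s\ge t/2\}$. For $t_*\le t\le t_1$, $u$ is $(k,a_t)$-flat on this cylinder, where
$$
k=\nabla\Phi(z),\qquad a_t=\sup_{[t/2,t]}\cG+C\osc(t)\le Ca.
$$
We require $t_0\ge2t_*$ and define $\Psi$ by \eqref{Psi}.

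({\it Phase error.}) Let $E(t)=\|\Psi(t)-\Phi(t)\|_{L^\infty}$. By \eqref{layer} and \eqref{Psibd}, $E\le Ca$ on $[t_*,t_0]$. For $t\ge t_0$, Corollary \ref{local} with $\tilde\Phi=\Phi$ gives $E(t)\le E(t-\tau(t))+Cat^{3/10}$. Since $t^{2/5}-(t-\tau(t))^{2/5}\ge\frac25t^{3/10}$, induction yields
\begin{equation}\label{E}
E(t)\le Cat^{2/5},\qquad t_*\le t\le t_1.
\end{equation}

({\it Descent through scales.}) Fix $z$ with $t_0\le t\le t_1$. Let $k=\nabla\Phi(z)$ and $w(s,y)=\Psi(s,y)-k\cdot y$. Say that $(b,M)$ \emph{holds at scale $\tau$} if
$$
|w(s,y)-w(s,y')|\le b|y-y'|+M\qquad\text{for all }(s,y),(s,y')\in\cC_\tau(z).
$$
By \eqref{E}, $(\osc(t),Cat^{2/5})$ holds at scale $\tau(t)$.

Suppose $(b,M)$ holds at a scale $\tau\in[\tau_0,\tau(t)]$. Let $\pi$ be the nearest-point projection onto $\BB(x,r(\tau))$, and solve \eqref{eik} with data
$$
\tilde\Phi(t-\tau,y)=k\cdot y+w(t-\tau,\pi y).
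$$
Since $\pi$ is $1$-Lipschitz, \eqref{Psibd} and the maximum principle give $|\nabla\tilde\Phi-k|\le Ca_t$ everywhere. By Lemma \ref{doubling}, $|\nabla\tilde\Phi-k|\le b+CM\tau^{-1/2}$ from time $t-\tau/4$ on. As $r(\tau/4)\le r(\tau)/2$, Corollary \ref{local} gives $|\Psi-\tilde\Phi|\le Ca_t\tau^{1/3}$ on $\cC_{\tau/4}(z)$. Therefore
$$
\big(b+CM\tau^{-1/2},\ Ca_t\tau^{1/3}\big)\quad\text{holds at scale }\tau/4.
$$
Let $\tau_1\ge\tau_0$ and $\tau(t_0)\ge4\tau_1$. Iterate until the scale lies in $[\tau_1,4\tau_1)$. Summing the geometric series, we find that $(b,M)$ holds at that scale with
\begin{equation}\label{bM}
b=\osc(t)+Cat^{-1/20}+Ca_t\tau_1^{-1/6},\qquad M=Ca_t\tau_1^{1/3}.
\end{equation}

({\it Unit scale.}) Apply Proposition \ref{improve} with $r=\sqrt{\tau_1}+10$ and $\eta=\tau_1^{-1/6}$. This is allowed if $t_0$ is so large that $Q_R(z)\subset\cC_{2\tau(t)}(z)$, and $\delta_0$ is so small that $a_t\le a_1$. Since $S_k\le Ca_t$, we obtain, using \eqref{Psibd}, a vector $k'$ with
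$$
g_{k'}+|\nabla\Psi-k'|\le Ca_t\tau_1^{-1/6}\qquad\text{on }\{t\}\times\BB(x,\sqrt{\tau_1}).
$$
Integrating $\nabla w$ along the radius in the direction $k'-k$ gives
$$
|k'-k|\le b+M\tau_1^{-1/2}+Ca_t\tau_1^{-1/6}.
$$
Now use $g_k\le g_{k'}+C|k'-k|$ and \eqref{bM}, and fix $\tau_1$ large. We get
\begin{equation}\label{close}
\cG(t)\le\tfrac14\sup_{[t/2,t]}\cG+C\osc(t)+Cat^{-1/20}.
\end{equation}
Choose $t_0$ with $Ct_0^{-1/20}\le1/8$, then $A\ge8C$, and then $\delta_0$. This gives $\cG(t)\le a/2$, as required.

({\it Conclusion.}) For $t\ge t_*$, \eqref{Psibd} bounds the left side of \eqref{est1} by $Ca_t\le CA\delta$, and \eqref{E} is \eqref{est2}. For $t\le t_*$ replace $\Psi$ by $\Phi$, and interpolate with a cutoff in time on $[t_*,2t_*]$. By \eqref{layer} both estimates persist. If $\osc(t)\to0$, then \eqref{close} gives $\limsup\cG\le\frac14\limsup\cG$, so $a_t\to0$.
\end{proof}

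\subsection{Admissible modulations}

\begin{proof}[Proof of Corollary \ref{corshock}]
Let $\Phi_0=\eps^{-1}\psi_0(\eps\,\cdot)$ and $\psi^\eps=\eps\Phi(\cdot/\eps)$, so that
$$
\D_t\psi^\eps=\omega(\nabla\psi^\eps)+\eps B(\nabla\psi^\eps):\nabla^2\psi^\eps.
$$
On bounded time intervals $|\psi^\eps-\psi|\le C\sqrt\eps$. This is the vanishing viscosity estimate of \cite{CL}. Its proof, by doubling variables with penalty $|x-y|^2/\sqrt\eps$, uses only $0\le B\le CI$.

Choose $\rho$ so that $\nabla\psi(t)$ has oscillation at most $\delta/8$ on balls of radius $\rho$ for $t\le T_*$. Put $T_1=\rho/(4C_0)$ and $T'=(T_*-T_1/2)_+$. We claim that $\nabla\psi^\eps\to\nabla\psi$ uniformly on $[0,T']\times\R^d$. This is trivial if $T'=0$. Otherwise let $\psi_1$ solve
$$
\D_t\psi_1-c(\nabla\psi)\cdot\nabla\psi_1=B(\nabla\psi):\nabla^2\psi,\qquad\psi_1(0)=0.
$$
By comparison, $|\psi^\eps-\psi-\eps\psi_1|\le C\eps^2t$. By \eqref{hess}, $|\nabla^2\psi^\eps|\le C(\eps^{-1}+(\eps t)^{-1/2})$. Interpolation proves the claim.

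Let $\tau=T_1/\eps$, so that $2r(\tau)\le\rho/\eps$ for small $\eps$. Given $(t,x)$ with $\eps t\le T'+T_1$, apply \eqref{gradloc} with $s_0=(t-\tau)_+$, $k=\nabla\psi(\eps s_0,\eps x)$ and $b=\delta/4$. For small $\eps$ we obtain $|\nabla\Phi-k|\le\delta/2$ on a cylinder containing the window at $(t,x)$. Thus $\Phi$ is $\delta$-admissible up to time $(T'+T_1)/\eps$. Take any $T\in(T_*,T'+T_1)$ and $\Psi^\eps=\eps\Psi(\cdot/\eps)$. Theorem \ref{main} gives the first estimate, and $|\Psi^\eps-\psi^\eps|=O(\eps^{3/5})$ gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlarge}]
In both cases $K$ is convex, so $\nabla\Phi$ stays in $K$.

(a) By \eqref{hess}, $\osc(t)\le C(|\log\delta|\,t^{-1/2}+t^{-1/40})$ for large $t$. So $\osc(t)\to0$, and $\osc(t)\le\delta$ for $t\ge t_2$, with $t_2\ge1$ depending only on $\delta$. Choose $\tau\ge t_2$ so that $r(\tau)/2\ge|\log\delta|+t_2$ and the term $C/\tau$ in \eqref{gradloc} is at most $\delta/4$. With $\rho=2r(\tau)$, \eqref{gradloc} gives $\osc(t)\le\delta$ for $t\le t_2$.

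(b) Let $k=\D_x\Phi$ and $Y=B(k)\D_xk$. Then
$$
\D_tY=B\,\D_x^2Y+(\omega'+B'\D_xk)\,\D_xY+\omega''Y^2/B.
$$
By the maximum principle $\omega''Y\le0$ for all time. Comparison of $|Y|$ with a spatially constant solution of $\dot y=-y^2/C$ then gives $|\D_xk|\le C/(\rho+t)$. Apply \eqref{gradloc} with $\tau=\delta^{-2}+t^{19/20}$ and $s_0=(t-\tau)_+$ to obtain
$$
\osc(t)\le\frac{C\tau}{\rho+s_0}+\frac C\tau.
$$
This tends to zero as $t\to\infty$. For small $\delta$ and large $\rho$ it is at most $\delta$ for all $t$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corstab}]
Take for $K$ a small closed ball about $k_*$. The maximum principle gives $|\nabla\Phi-k_*|\le\delta$ for all time. So Theorem \ref{main} applies with $T=\infty$ and $C\delta$ in place of $\delta$.
\end{proof}

\section{Smooth modulations}\label{s:smooth}

We work under the hypotheses of Theorem \ref{smooth}. Substitute \eqref{wkb} in \eqref{rdeps}. The terms of order $\eps^0$ vanish, and those of order $\eps^{j+1}$ give
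$$
-LU_{j+1}+\D_t\varphi_j\,p'-\D_i\varphi_j\,A_ip'=\mathcal F_j,
$$
where $k=\nabla\psi$ and $\mathcal F_j$ is determined by $U_0,\dots,U_j$ and $\varphi_0,\dots,\varphi_{j-1}$. By \eqref{pk} this is solvable for $U_{j+1}$ exactly when $\D_t\varphi_j-c(\nabla\psi)\cdot\nabla\varphi_j=(h,\mathcal F_j)$. We solve this transport equation with zero data and normalize by $(h,U_{j+1})=0$. By induction all terms have bounded derivatives of all orders, and the residual is $O(\eps^{m+1})$ in $L^\infty$.

Return to the variables of \eqref{rd}, and let $\cP=\D_t+f'(u^{\eps,m})-D_{ij}\D_i\D_j$.

\begin{prop}\label{linfty}
For small $\eps$, bounded solutions of $\cP Z=0$ satisfy $\|Z(t)\|_{L^\infty}\le C\|Z(s)\|_{L^\infty}$ for $0\le s\le t\le T/\eps$, with $C$ independent of $\eps$.
\end{prop}

\begin{proof}
It suffices to treat intervals $[s,t_1]$ of length at most $T_1/\eps$, for some fixed $T_1>0$. Let $M$ be the supremum of $|Z|$ on such an interval. Write $\kappa(z)=\nabla\psi(\eps z)$ and let $\theta(z)$ be the phase in \eqref{wkb}. Then
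$$
u^{\eps,m}=p(\kappa,\theta)+O(\eps),\qquad\D\theta=(\omega(\kappa),\kappa)+O(\eps),
$$
and all derivatives of $\kappa$ and $\D\theta$ are $O(\eps)$. Profiles are evaluated at $(\kappa,\theta)$ below.

Fix a large $\rho$. There is $t_\rho$ such that, for small $\eps$ and each $(t,x)$ with $s+t_\rho\le t\le t_1$, some $b\in\R$ satisfies
\begin{equation}\label{nearp}
|Z(t,\cdot)-bp'|\le M/\rho\quad\text{on }\BB(x,\rho^2).
\end{equation}
Otherwise translates of $Z/M$, with $\eps\to0$ and $t-s\to\infty$, would converge to a bounded solution of \eqref{lin} contradicting Lemma \ref{liouville}. Clearly $|b|\le CM$.

We estimate $b$ by duality. For $t'\le t$, let $X(t')$ solve $\dot X=-c(\kappa(t',X))$ with $X(t)=x$. Let $\hat c(t')$ and $\hat B(t')$ be the values of $c(\kappa)$ and $B(\kappa)$ on this curve. Let $\phi(t',\cdot)$ be the Gaussian density with mean $X(t')$ and covariance $\rho^2I+2\int_{t'}^t\hat B$. Then $\D_{t'}\phi=\hat c\cdot\nabla\phi-\hat B:\nabla^2\phi$ and, for $l\ge1$,
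$$
\|\nabla^l\phi\|_{L^1}\le C(\rho^2+t-t')^{-l/2},\qquad\big\||y-X|\,\nabla^l\phi\big\|_{L^1}\le C.
$$
By \eqref{hj} and \eqref{B}, we can solve for $h_{ij}$ with $L^*h_{ij}$ equal to the symmetrization in $(i,j)$ of $B_{ij}h-D_{ij}^Th+c_jh_i-A_j^*h_i$. Set
$$
Y=\phi h-\D_i\phi\,h_i+\D_i\D_j\phi\,h_{ij}.
$$
For a scalar function $\chi$ and a smooth profile $\zeta$,
$$
\cP^*(\chi\zeta)=-\D_{t'}\chi\,\zeta-\chi L^*\zeta+\D_j\chi\,A_j^*\zeta-\D_i\D_j\chi\,D_{ij}^T\zeta+O(\eps)(|\chi|+|\nabla\chi|).
$$
In $\cP^*Y$ the explicit terms with at most two derivatives of $\phi$ cancel, except for factors $\hat c-c$ and $\hat B-B$, which are $O(\eps|y-X|)$. Hence $\|\cP^*Y(t')\|_{L^1}\le C\eps+C(\rho^2+t-t')^{-3/2}$, and so
$$
\Big|\int Y(t)\cdot Z(t)\,dy\Big|\le C\|Z(s)\|_{L^\infty}+C(T_1+\rho^{-1})M.
$$
As $h\cdot p'-1$ has mean zero in $\theta$, one integration by parts gives $\int\phi(t)\,h\cdot p'\,dy=1+O(\rho^{-1}+\eps)$. By \eqref{nearp}, the integral on the left is therefore $b+O(M/\rho)$ when $\eps\le1/\rho$. This bounds $b$, and hence $Z(t,x)$. Using Gronwall's inequality for $t\le s+t_\rho$, we arrive at
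$$
M\le C(\rho)\|Z(s)\|_{L^\infty}+C(T_1+\rho^{-1})M.
$$
Take $\rho$ large and $T_1$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
The difference $v=u-u^{\eps,m}$ satisfies $\cP v=O(\eps^{m+1}+|v|^2)$. Let $M(t)$ be the supremum of $|v|$ up to time $t\le T/\eps$. Proposition \ref{linfty} and Duhamel's formula give $M\le C(\nu+\eps^m+\eps^{-1}M^2)$. Since $m\ge2$, the ratio $(\nu+\eps^m)/\eps$ is small when $c_0$ and $\eps$ are. A continuity argument yields $M\le2C(\nu+\eps^m)$.
\end{proof}

\appendix

\section{Maximum principles for the viscous eikonal equation}\label{s:app}

We recall the following classical facts. For Lipschitz data, \eqref{eik} has a unique global solution that is continuous for $t\ge0$, smooth for $t>0$, and uniformly Lipschitz in $x$. The comparison principle holds, $\nabla\Phi$ stays in the closed convex hull of the essential range of $\nabla\Phi_0$, and
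\begin{equation}\label{hess}
|\nabla^2\Phi|\le C(V+t^{-1/2}),\qquad|\D_t\nabla\Phi|\le C(V+t^{-1}),
\end{equation}
with $C$ depending on the Lipschitz constant. If $\nabla\Phi_0\in C_b^\infty$, the derivatives of $\nabla\Phi$ are bounded up to $t=0$. The bounds \eqref{hess} are the interior H\"older gradient and Schauder estimates \cite[Chs.\ IV, VI]{LSU}, applied to $\rho^{-1}\Phi(\rho^2t,\rho x)$. The rescaled equations are uniform for $\rho\le1$. When $V=0$ they are uniform for all $\rho$, after subtracting $\omega t$ from $\Phi$.

\begin{lem}\label{barrier}
Given $C_1\ge2$, let $C_0=2C_1$ in \eqref{cyl}, and let $\tau\ge3$. Let $W$ be continuous on $[0,\tau]\times\BB(0,r(\tau))$ and smooth for $t>0$, with $W(0)\le0$ and
$$
\D_tW\le\mathsf B:\nabla^2W+\beta(t)|\nabla W|+\nu,\qquad\beta(t)=C_1(V+t^{-1/2}),
$$
where $0\le\mathsf B(t,x)\le C_1I$ and $\nu\ge0$. If either $W\le a$ or $|\nabla W|\le a$ throughout, with $a>0$, then $W\le\nu\tau+Ca/\tau$ for $|x|\le r(\tau)/2$.
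\end{lem}

\begin{proof}
Write $r=r(\tau)$ and
$$
U=\exp\Big[\tau^{-1/2}\Big(\sqrt{|x|^2+\tau}-r+\int_0^t\beta\Big)+C_2t/\tau\Big].
$$
For large $C_2$ we have $\D_tU>\mathsf B:\nabla^2U+\beta|\nabla U|$. On $|x|=r$ we have $U\ge1$, and the outward derivative of $U$ exceeds $1/(2\sqrt\tau)$. So $W-\nu t-2a\sqrt\tau\,U$ has no positive maximum, either inside or on the lateral boundary. Finally, $U\le C\tau^{-2}$ for $|x|\le r/2$.
\end{proof}

We fix $C_1$ large enough for the application in Corollary \ref{local} and for the next one. It depends only on $\omega$, $B$ and the constant in \eqref{hess}. Spatial difference quotients of a solution $\Phi$ are bounded and satisfy the differential inequality of Lemma \ref{barrier} with $\nu=0$. Hence
\begin{equation}\label{gradloc}
\begin{gathered}
|\nabla\Phi(s_0,\cdot)-k|\le b\ \text{ on }\BB(x,2r(\tau))\\
\Longrightarrow\quad|\nabla\Phi-k|\le b+C/\tau\ \text{ on }[s_0,s_0+\tau]\times\BB(x,r(\tau)/2).
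\end{gathered}
\end{equation}

\begin{lem}\label{doubling}
Let $\Phi$ solve \eqref{eik} and let $w=\Phi-k\cdot x$. If $|w(0,x)-w(0,y)|\le b|x-y|+M$ for all $x,y$, then $|\nabla w(t,\cdot)|\le b+CMt^{-1/2}$ for $t>0$, with $C$ depending only on $\beta_0$.
\end{lem}

\begin{proof}
The function $\varrho(t,r)=br+M\operatorname{erf}(r/\sqrt{16\beta_0t})$ solves $\D_t\varrho=4\beta_0\D_r^2\varrho$. For $\nu>0$ let
$$
P=w(t,x)-w(t,y)-\varrho(t,|x-y|)-\nu\big(\langle x\rangle+\langle y\rangle+C_3(t+\sqrt t)\big).
$$
Comparing $\Phi$ with its translates gives $w(t,x)-w(t,y)\le b|x-y|+M$, so $P\to-\infty$ at infinity. Since $w$ is Lipschitz in $x$ and $w(t)\to w(0)$ uniformly, $\limsup_{t\to0}\sup_{x,y}P\le0$. So if $P$ is positive somewhere, it has a positive maximum at a point with $t>0$ and $x\ne y$.

At that point $|\nabla\Phi(t,x)-\nabla\Phi(t,y)|\le2\nu$. Let $X=\nabla^2\Phi(t,x)-\nabla^2\Phi(t,y)$ and $e=(x-y)/|x-y|$. Moving $x$ and $y$ by the same vector gives $X\le C\nu I$. Moving them in the directions $e$ and $-e$ gives $e\cdot Xe\le4\D_r^2\varrho+C\nu$. Since $B\ge\beta_0\,e\otimes e$, equations \eqref{eik} and \eqref{hess} yield
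$$
\D_t\big(w(t,x)-w(t,y)\big)\le4\beta_0\D_r^2\varrho+C\nu(1+t^{-1/2}).
$$
For large $C_3$ this contradicts $\D_tP=0$. Hence $P\le0$. Letting $\nu\to0$ and then $y\to x$ gives $|\nabla w|\le\D_r\varrho(t,0)$, which is the stated bound.
\end{proof}

\end{document}
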